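\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\LPR}{\mathrm{LPR}}

\begin{document}

\title[Failure of Rubio de Francia's inequality]{Rubio de Francia's Inequality Fails in Schatten Classes and Noncommutative Orlicz Spaces}
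\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46L52, 42B25 (Primary); 46B09, 47B10, 05D10 (Secondary)}

\begin{abstract}
The Littlewood--Paley--Rubio de Francia inequality is shown to fail for functions with values in the Schatten class $\cS^p$, for every $p\neq 2$. Hence it does not follow from the UMD property and type $2$. More generally, a noncommutative Orlicz or symmetric space over a type II factor satisfies the inequality only if it is $L^2$. We also prove that the known range of the Coifman--Rubio de Francia--Semmes multiplier theorem for $\cS^p$-valued functions is optimal up to the endpoint. The counterexamples come from a weighted $*$-morphism into a free group algebra, which is carried over to matrices by Ramsey's theorem.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the Littlewood--Paley inequality for arbitrary intervals, for functions with values in noncommutative spaces. Rubio de Francia \cite{RdF} proved that the square function of any family of disjoint frequency intervals is bounded on $L^q(\bR)$ for $2\le q<\infty$. A Banach space for which the vector-valued version holds is said to have the property $\LPR_q$ \cite{BGT}. Such a space is UMD and has type $2$, and for intervals of equal length these two conditions are also sufficient \cite{HTY}. For arbitrary intervals the main positive result concerns Banach lattices whose $2$-concavification is UMD \cite{PSX}. It has been an open problem whether UMD and type $2$ suffice in general, the test case being the Schatten classes $\cS^p$ with $2<p<\infty$ (see \cite{HTY}, \cite{PSX}). We show that the answer is negative for every such $p$. We know of no earlier solution.

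The approach bears some resemblance to the work of Labuschagne and Majewski \cite{LM}. They treat noncommutative Orlicz spaces through singular value functions, regard $*$-morphisms as composition operators, and read off the effect of a morphism $J$ from the density of $\tau_2\circ J$ with respect to $\tau_1$. We build a weighted morphism whose density, at the level of $L^4$, is essentially $|1-\zeta|^2$ on the circle. This weight belongs to the Muckenhoupt class $A_4$, so the Hilbert transform tolerates it. It does not belong to $A_2$, which is the class in Rubio de Francia's weighted $L^4$ inequality. The difficulty is to realise it without destroying the order of the frequencies.

Section 2 fixes notation and reduces the problem to cutting the rows of a matrix into intervals. The weight is constructed in section 3, in the algebra of a group which acts on the line. In section 4 we produce $*$-morphisms from this algebra into matrices which preserve the trace and almost preserve the order. Section 5 combines the two constructions. The main result (Theorem \ref{main}) is proved in section 6, where we also find the sharp range of the multiplier theorem of Hyt\"onen and Potapov \cite{HP} for Schatten classes, up to the endpoint (Theorem \ref{mult}).

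\section{Preliminaries}

Let $\M$ be a semifinite von Neumann algebra with a faithful normal semifinite trace $\tau$. We write $\tM$ for the $\tau$-measurable operators and $\mu(x)$ for the generalised singular value function \cite{FK}. A rearrangement invariant Banach function norm $\rho$ on $(0,\tau(1))$ with the Fatou property defines the Banach space $L^\rho(\tM)=\{x\in\tM:\rho(\mu(x))<\infty\}$ \cite{DDdP}. Taking for $\rho$ the Luxemburg norm of an Orlicz function $\varphi$ gives the noncommutative Orlicz space $L^\varphi(\tM)$ \cite[Section 2]{LM}.

On the matrix algebra $M_n$ we write $\Tr$ for the usual trace, $\tr=n^{-1}\Tr$, and $e_{rs}$ for the matrix units. The Schatten norms $\|\cdot\|_p$ of square or rectangular matrices always refer to $\Tr$. For $2\le p<\infty$ the space $\cS^p$ is UMD and has type $2$ (see \cite{PX}).

For a bounded interval $I\subset\bR$ let $P_I$ be the Fourier multiplier with symbol $\chi_I$. We normalise the Fourier transform so that $e^{i\lambda t}$ has frequency $\lambda$.

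\begin{definition}
Let $2\le q<\infty$. A Banach space $X$ has $\LPR_q$ with constant $C$ if
$$\Big(\bE\Big\|\sum_k\varepsilon_kP_{I_k}F\Big\|^2_{L^q(\bR;X)}\Big)^{1/2}\le C\|F\|_{L^q(\bR;X)}$$
for every finite family of disjoint bounded intervals $I_k$ and every Schwartz function $F$ with values in a finite dimensional subspace of $X$. Here the $\varepsilon_k$ are independent random signs.
\end{definition}

The property passes to subspaces. Hilbert spaces have it by \cite{RdF}, and every space with $\LPR_q$ has type $2$ \cite{HTY}.

\begin{definition}
A \emph{row partition of length $L$} on $M_n$ is a choice of integers
$$1=c_{r,0}\le c_{r,1}\le\dots\le c_{r,L}=n+1\qquad(1\le r\le n).$$
For $y\in M_n$ and $0\le j<L$, the matrix $y^{(j)}$ has entries $y_{rs}$ when $c_{r,j}\le s<c_{r,j+1}$, and $0$ otherwise. We let $\cC y$ be the $Ln\times n$ matrix obtained by stacking $y^{(0)},\dots,y^{(L-1)}$ in a column, and put
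$$\cA y=\sum_j(-1)^jy^{(j)},\qquad y_\varepsilon=\sum_{r,j}\varepsilon_{r,j}\,e_{rr}\,y^{(j)}$$
for any scalars $\varepsilon=(\varepsilon_{r,j})$.
\end{definition}

Thus $|\cC y|^2=\sum_j|y^{(j)}|^2$, and both $\cC$ and $\cA$ are isometries for $\|\cdot\|_2$. If the $\varepsilon_{r,j}$ are independent random signs and $e\in M_n$ is a projection, then
\begin{equation}\label{signs}
\bE\|y_\varepsilon e\|_2^2=\|(\cC y)e\|_2^2 .
\end{equation}

The next observation is the usual passage from Schur multipliers to Fourier multipliers (compare \cite{NR}).

\begin{proposition}\label{fourier}
Let $X$ be $M_n$ with a unitarily invariant norm $\|\cdot\|$, and let $1\le q\le\infty$. Fix a row partition and distinct powers of two $\nu_1,\dots,\nu_n>n$, and put
$$I_{r,j}=\big[\nu_r+c_{r,j}-\tfrac12,\ \nu_r+c_{r,j+1}-\tfrac12\big)\subset[\nu_r,2\nu_r).$$
For each $y\in M_n$ there is a Schwartz function $F$ with spectrum in $\bigcup I_{r,j}$ such that $\|F\|_{L^q(\bR;X)}=\|y\|$ and
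$$\Big\|\sum_{r,j}\varepsilon_{r,j}P_{I_{r,j}}F\Big\|_{L^q(\bR;X)}=\|y_\varepsilon\|\qquad\text{for all scalars }\varepsilon_{r,j}.$$
In particular, if $X$ has $\LPR_q$ with constant $C$, then $\bE\|y_\varepsilon\|^2\le C^2\|y\|^2$.
\end{proposition}

\begin{proof}
Choose a Schwartz function $\phi$ with $\|\phi\|_q=1$ and spectrum in $(-\frac12,\frac12)$. Let $U(t)=\sum_re^{i\nu_rt}e_{rr}$ and $V(t)=\sum_se^{ist}e_{ss}$, and put $F(t)=\phi(t)U(t)yV(t)$. The $(r,s)$ entry of $F$ has spectrum within distance less than $\frac12$ of $\nu_r+s$. Hence $\sum\varepsilon_{r,j}P_{I_{r,j}}F=\phi\,Uy_\varepsilon V$, and $U(t)$, $V(t)$ are unitary.
\end{proof}

Omitting $\phi$ gives the same statement on the circle, so all the counterexamples below have periodic versions.

\section{A weight produced by free products}

Let $G=\bF_N\times\bZ$, where $\bF_N$ is free on $a_1,\dots,a_N$ and $z$ generates the central factor $\bZ$. Elements of the $*$-algebra $M_2\otimes\bC[G]$ are finitely supported functions $b:G\to M_2$, and $\tau_G(b)=\tr b(1)$ is a trace on it. Define
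$$v_k=\begin{pmatrix}0&a_k\\-a_k^{-1}z&0\end{pmatrix},\qquad u_k=\frac{1+v_k}{\sqrt2},\qquad u=u_1u_2\cdots u_N .$$
Each $v_k$ is unitary and $v_k^2=-z$.

We need two facts about $u$. The first is that its support is short, for a suitable way of ordering $G$. The proof is a ping-pong construction of the kind used to put circular orders on free products \cite{BS}.

\begin{lemma}\label{action}
There is an action of $G$ on $\bR$ by increasing bijections such that $z\cdot t=t+1$, and $g\cdot0\in[0,\frac12]$ for every $g$ in the support of $u$.
\end{lemma}

\begin{proof}
Put $\theta_k=2^{-k-1}$ for $0\le k\le N$. For $k\ge1$ let $a_k$ act on $[0,1]$ by the piecewise linear function whose graph has the vertices
$$(0,\tfrac32\theta_k),\quad(\theta_k,2\theta_k),\quad(2\theta_k,1+\theta_k),\quad(1,1+\tfrac32\theta_k),$$
and extend it by $a_k\cdot(t+1)=a_k\cdot t+1$. These are increasing bijections commuting with the translation $z$, so they define an action of $G$. We have
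$$a_k\cdot[0,\theta_k]=[\tfrac32\theta_k,2\theta_k],\qquad a_k^{-1}z\cdot[0,\theta_k]\subset a_k^{-1}\cdot[2\theta_k,1+\theta_k]=[\theta_k,2\theta_k].$$
So each of $1$, $a_k$, $a_k^{-1}z$ maps $[0,\theta_k]$ into $[0,\theta_{k-1}]$. An element of the support of $u$ has the form $g_1\cdots g_N$ with $g_k\in\{1,a_k,a_k^{-1}z\}$. It therefore maps $[0,\theta_N]$ into $[0,\theta_0]$.
\end{proof}

The second fact concerns moments. For $\zeta\in\bT$ and $b\in M_2\otimes\bC[G]$, let $b[\zeta]\in M_2\otimes\bC[\bF_N]$ be obtained by substituting $\zeta$ for $z$. Let $\cE:M_2\otimes\bC[\bF_N]\to M_2$ take the coefficient of the identity, and let $\tau_0=\tr\circ\,\cE$. Then $b(1)=\int_\bT\cE(b[\zeta])\,d\zeta$, where $d\zeta$ is normalised Haar measure. Put
$$\kappa(\zeta)=\tfrac14|1-\zeta|^2 .$$
The linear growth in $N$ below is a familiar feature of products of free variables (compare \cite{Kar}). We verify what we need directly.

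\begin{lemma}\label{moments}
For every $\zeta\in\bT$ we have $\cE(u[\zeta]^*u[\zeta])=\cE(u[\zeta]u[\zeta]^*)=1$, and
$$\tau_0\big(|u[\zeta]|^4\big)=1+N\kappa(\zeta),\qquad\tau_0\big(|u[\zeta]|^6\big)\le\tfrac32\big(1+N\kappa(\zeta)\big)^2 .$$
\end{lemma}

\begin{proof}
Fix $\zeta$ and drop it from the notation. We have $u_1\cdots u_k=2^{-k/2}\sum_Hv_H$, where $H$ runs over the subsets of $\{1,\dots,k\}$ and the unitary $v_H$ is the ordered product of the $v_l$ with $l\in H$. If $l$ lies in exactly one of $H$ and $H'$, then $a_l$ has exponent sum $\pm1$ in every word occurring in $v_H^*v_{H'}$ or $v_Hv_{H'}^*$. So $\cE$ vanishes on these products. This proves the first claim, and shows that $B_k=|u_1\cdots u_k|^2$ satisfies $\cE(B_k)=1$.

Since $v_k^*=-\bar\zeta v_k$, we have $u_ku_k^*=1+y$, where $y=\frac12(1-\bar\zeta)v_k$ is self-adjoint and $y^2=\kappa$. Write $B=B_{k-1}$, with $B_0=1$. As $B_k=u_k^*Bu_k$,
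$$\tau_0(B_k^m)=\tau_0\big((B(1+y))^m\big).$$
Expand the right side. Terms with an odd number of factors $y$ have trace zero, since $a_k$ has odd exponent sum in all their words. If $w,w'$ are words in $a_1,\dots,a_{k-1}$, then $wa_k^{\pm1}w'a_k^{\pm1}$ can be trivial only when $w=w'=1$. Hence for $l=1,2$,
$$\tau_0(B^lyBy)=\tau_0\big(\cE(B^l)\,y\,\cE(B)\,y\big)=\kappa\,\tau_0(B^l).$$
It follows that
$$\tau_0(B_k^2)=\tau_0(B^2)+\kappa,\qquad\tau_0(B_k^3)=\tau_0(B^3)+3\kappa\,\tau_0(B^2).$$
Therefore $\tau_0(B_N^2)=1+N\kappa$ and $\tau_0(B_N^3)=1+3N\kappa+\frac32N(N-1)\kappa^2$.
\end{proof}

For a polynomial $Q$ the lemma gives
$$\tau_G\big(|Q(z)u|^4\big)=\int_\bT|Q|^4\,(1+N\kappa)\,d\zeta .$$
So $Q\mapsto Q(z)u$ is the weighted morphism announced in the introduction. We apply it to a Dirichlet kernel. Fix an integer $L\ge1$, take $N=L^2$, and put
$$f_j=L^{-1/2}z^ju\quad(0\le j<L),\qquad f=\sum_jf_j,\qquad\tilde f=\sum_j(-1)^jf_j ,$$
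$$b_1=\sum_j|f_j|^2=|u|^2,\qquad b_2=|\tilde f|^2,\qquad\Lambda_1=L^2,\qquad\Lambda_2=L^3 .$$

\begin{corollary}\label{numbers}
We have $(f^*f)(1)=(ff^*)(1)=1$ and $\tau_G(|f|^4)\le2L$. For $i=1,2$,
$$\tau_G(b_i)=1,\qquad\tau_G(b_i^2)\ge\tfrac12\Lambda_i,\qquad\tau_G(b_i^3)\le6\Lambda_i^2 .$$
\end{corollary}

\begin{proof}
Let $D(\zeta)=1+\zeta+\dots+\zeta^{L-1}$. Then $f[\zeta]=L^{-1/2}D(\zeta)u[\zeta]$ and $\tilde f[\zeta]=L^{-1/2}D(-\zeta)u[\zeta]$. Parseval's formula gives
$$\int|D|^2=L,\qquad\int|D|^4=\frac{2L^3+L}3,\qquad\int|D|^4\kappa=\frac14\int|D|^2|1-\zeta^L|^2=\frac L2 .$$
Also $\int|D|^6\le L^5$ and $\int\kappa=\frac12$. Now apply Lemma \ref{moments}. The claims about $f^*f$, $ff^*$ and $\tau_G(b_i)$ follow at once, and $\tau_G(|f|^4)\le L^{-2}(L^3+NL/2)\le2L$. Next $\tau_G(b_1^2)=1+N/2$. Since $\kappa(-\zeta)=1-\kappa(\zeta)$,
$$\tau_G(b_2^2)\ge L^{-2}N\int|D|^4(1-\kappa)=\frac{2L^3}3-\frac L6\ge\frac{L^3}2 .$$
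Finally $\frac32(1+N\kappa)^2\le6L^4$, so $\tau_G(b_1^3)\le6L^4$ and $\tau_G(b_2^3)\le L^{-3}\cdot L^5\cdot6L^4=6L^6$.
\end{proof}

\section{Morphisms that preserve trace and order}

The group $G$ is not amenable when $N\ge2$. We therefore cannot pass to matrices by the F{\o}lner set argument of \cite{NR}, and on free groups the transference between Fourier and Schur multipliers is known to fail in general \cite{GPPW}. For multipliers defined by an order there is a substitute.

\begin{theorem}\label{model}
Let $G=\bF_N\times\bZ$ act on $\bR$ by increasing bijections, with $z\cdot t=t+1$. Let $W\subset G$ be finite and let $\delta>0$. Then there are a finite set $Y$ with a right action of $G$, a function $h:Y\to\bZ$ and a subset $Y_0\subset Y$ with $|Y_0|\ge(1-\delta)|Y|$, such that
\begin{enumerate}
\item no element of $W\setminus\{1\}$ has a fixed point in $Y$;
\item if $y\in Y_0$, $g,g'\in W$ and $g\cdot0<g'\cdot0$, then $h(yg)<h(yg')$.
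\end{enumerate}
\end{theorem}

The proof rests on the following lemma. Its first half is a known way of converting Ramsey's theorem into an almost invariant measure (compare \cite{Pes}, \cite{Moo}).

\begin{lemma}\label{ramsey}
Let $\Omega\subset\bR$ be finite and nonempty, and let $\eta>0$. There are a nonempty finite set $X$ with a right action of $\bF_N$, and strictly increasing maps $t_x:\Omega\to\bZ$ $(x\in X)$, with the following property. For each $c\in\{a_1^{\pm1},\dots,a_N^{\pm1}\}$, all but at most $\eta|X|$ points $x$ satisfy
\begin{equation}\label{compatible}
t_{xc}(\omega)=t_x(c\cdot\omega)\quad\text{whenever }\omega\in\Omega\text{ and }c\cdot\omega\in\Omega .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega_k=\{\omega\in\Omega:a_k\cdot\omega\in\Omega\}$. For a large integer $M$, let $Z_k$ be the set of strictly increasing maps $\Omega_k\to\{1,\dots,M\}$. Such a map is determined by its range, so we may identify $Z_k$ with the subsets of $\{1,\dots,M\}$ of size $|\Omega_k|$. A strictly increasing map $t:\Omega\to\{1,\dots,M\}$ yields two elements of $Z_k$, namely $\alpha_k(t)=t|_{\Omega_k}$ and $\beta_k(t)=(t\circ a_k)|_{\Omega_k}$. Consider the vectors
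$$\gamma(t)=\big(\delta_{\alpha_k(t)}-\delta_{\beta_k(t)}\big)_{k=1}^N$$
in the real space $\ell^1(Z_1\sqcup\dots\sqcup Z_N)$.

We claim that for large $M$ some convex combination of these vectors has norm less than $\eta$. If not, separation gives functions $\psi_k:Z_k\to[-1,1]$ with
$$\sum_k\big(\psi_k(\alpha_k(t))-\psi_k(\beta_k(t))\big)\ge\eta\qquad\text{for every }t.$$
Divide $[-1,1]$ into finitely many intervals of length at most $\eta/2N$, and colour each element of $Z_k$ by the interval containing its value under $\psi_k$. Apply the finite Ramsey theorem $N$ times. If $M$ exceeds a bound depending only on $|\Omega|$, $N$ and $\eta$, we obtain a set of $|\Omega|$ integers which is homogeneous for all $N$ colourings. For the map $t$ having this set as its range, the sum above is at most $\eta/2$. This contradiction proves the claim.

The convex combination may be taken with rational coefficients. After repeating terms, it is the average of a finite family $(\gamma(t_x))_{x\in X}$. For each $k$ we then have
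$$\sum_{\alpha\in Z_k}\big|\#\{x:\alpha_k(t_x)=\alpha\}-\#\{x:\beta_k(t_x)=\alpha\}\big|<\eta|X| .$$
Matching these sets as far as possible for each $\alpha$, we find a permutation $x\mapsto xa_k$ of $X$ such that $\alpha_k(t_{xa_k})=\beta_k(t_x)$ for all but at most $\eta|X|$ points. This is \eqref{compatible} for $c=a_k$. If it holds for $x$ and $a_k$, then it holds for $xa_k$ and $a_k^{-1}$. The $N$ permutations define the action of $\bF_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Choose $R\ge1$ so that every element of $W$ is of the form $wz^l$, with $w\in\bF_N$ of length $|w|\le R$ and $|l|\le R$. Choose an integer $K>2R$ with $2R/K\le\delta/2$, and put
$$\Omega=\{w\cdot m:\ |w|\le R,\ m=0,1,\dots,K-1\}.$$
Apply Lemma \ref{ramsey}. Call $x\in X$ \emph{good} if \eqref{compatible} holds at the point $xw$ for every $|w|\le R$ and every letter $c$. The proportion of points which are not good is at most $2N\eta\cdot\#\{w:|w|\le R\}$, and we take $\eta$ so that this is at most $\delta/2$. Let $x$ be good, let $w=c_1\cdots c_d$ be a reduced word with $d\le R$, and let $0\le m<K$ be an integer. All the points $c_l\cdots c_d\cdot m$ lie in $\Omega$, so
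\begin{equation}\label{along}
t_{xw}(m)=t_{xc_1\cdots c_{d-1}}(c_d\cdot m)=\dots=t_x(w\cdot m).
\end{equation}

Free groups are residually finite. Let $\Gamma$ be a finite quotient of $\bF_N$ in which no nontrivial word of length at most $R$ becomes trivial. Put $Y=X\times\Gamma\times\bZ/K\bZ$, with the action
$$(x,\gamma,m)\,wz^l=(xw,\gamma w,m+l).$$
The last two coordinates ensure (1). Represent $m$ by an integer in $[0,K)$, and put $h(x,\gamma,m)=t_x(m)$. Let $Y_0$ consist of the points with $x$ good and $R\le m<K-R$. Then $|Y_0|\ge(1-\delta)|Y|$. For $y=(x,\gamma,m)\in Y_0$ and $g=wz^l\in W$, formula \eqref{along} gives
$$h(yg)=t_{xw}(m+l)=t_x\big(w\cdot(m+l)\big)=t_x(m+g\cdot0).$$
Since $t_x$ is strictly increasing, (2) follows.
\end{proof}

Let $\pi(g)$ be the permutation matrix whose $(y,y')$ entry is $1$ when $y'=yg$. With $n=2|Y|$, the formula $J(b)=\sum_gb(g)\otimes\pi(g)$ defines a unital $*$-morphism
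$$J:M_2\otimes\bC[G]\to M_n .$$
If $b$ is supported in $W$, then by (1) each diagonal $2\times2$ block of $J(b)$ equals $b(1)$. In particular
\begin{equation}\label{trace}
\tr J(b)=\tau_G(b)\qquad\text{for }b\text{ supported in }W.
\end{equation}

\section{Contractions with concentrated square functions}

\begin{theorem}\label{matrix}
For every integer $L\ge1$ there are $n$, a matrix $x\in M_n$ with $\|x\|_\infty\le1$, a row partition of length $L$, and projections $e_1,e_2\in M_n$ such that
$$\tr e_1\le\frac4L,\qquad\|(\cC x)e_1\|_2\ge10^{-3}\sqrt n ,$$
$$\tr e_2\le\frac4{L^2},\qquad\|(\cA x)e_2\|_2\ge10^{-3}\sqrt n .$$
\end{theorem}

\begin{proof}
Use the elements of Corollary \ref{numbers} and the action of Lemma \ref{action}. Apply Theorem \ref{model} with a set $W$ containing the supports of all the $f_j$ and of $f^*f$, $ff^*$, $|f|^4$, $b_i$, $b_i^2$, $b_i^3$ $(i=1,2)$. Take $\delta$ so small that $\delta L2^N\le10^{-4}$. Enumerate the index set $\{1,2\}\times Y$ of $M_n$ so that $h$ is nondecreasing. Let $P$ be the diagonal projection onto the indices in $\{1,2\}\times Y_0$, and put $x_1=PJ(f)$.

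We first choose the row partition. In a row lying over $y\in Y_0$, the nonzero entries of $J(f_j)$ are in columns lying over points $yg$, with $g$ in the support of $f_j$. For such $g$ we have $g\cdot0\in[j,j+\frac12]$ by Lemma \ref{action}. So by Theorem \ref{model}(2), these columns precede the corresponding columns for $J(f_{j'})$ whenever $j<j'$. The remaining rows of $x_1$ vanish. Hence there is a row partition of length $L$ with
$$x_1^{(j)}=PJ(f_j)\qquad(0\le j<L).$$
By Corollary \ref{numbers}, the matrices $J(f^*f)$ and $J(ff^*)$ have all diagonal entries equal to $1$. Thus every row and every column of $x_1$ has Euclidean norm at most $1$. Also $\|x_1\|_4^4\le2Ln$ by \eqref{trace}.

Next we locate the mass of $\cC x_1$ and $\cA x_1$. Let $q_i$ be the spectral projection of $B_i=J(b_i)$ for the interval $[\Lambda_i/4,\infty)$. By \eqref{trace} and Corollary \ref{numbers}, $\tr q_i\le4/\Lambda_i$, and the Cauchy--Schwarz inequality gives
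$$\tfrac12\Lambda_i\le\tr B_i^2\le\tfrac14\Lambda_i+(\tr B_i^3)^{1/2}(\tr B_iq_i)^{1/2}.$$
Hence $\tr(B_iq_i)\ge1/96>10^{-2}$. Now $B_1$ is the squared modulus of the column $(J(f_j))_j$, and $B_2=|J(\tilde f)|^2$. The matrices $\cC x_1$ and $\cA x_1$ are obtained from these two by inserting $P$. Since $\|J(u)\|_\infty\le2^{N/2}$, this changes each of them by at most $(\delta nL2^N)^{1/2}\le10^{-2}\sqrt n$ in the norm $\|\cdot\|_2$. Therefore
\begin{equation}\label{first}
\|(\cC x_1)q_1\|_2\ge0.09\sqrt n,\qquad\|(\cA x_1)q_2\|_2\ge0.09\sqrt n .
\end{equation}

We now spread out the singular values of $x_1$. Let $\xi_1,\dots,\xi_n$ be its rows. Let $d_1,\dots,d_L$ be diagonal matrices with independent random signs on their diagonals. Let $l(1),\dots,l(n)$ be uniformly distributed in $\{1,\dots,L\}$, independently of each other and of the signs. Let $x_2$ be the matrix with rows $\xi_rd_{l(r)}$. For $r\ne r'$, separating the cases $l(r)=l(r')$ and $l(r)\ne l(r')$ gives
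$$\bE\,|\langle\xi_rd_{l(r)},\xi_{r'}d_{l(r')}\rangle|^2\le\frac1L|\langle\xi_r,\xi_{r'}\rangle|^2+\sum_s|\xi_r(s)|^2|\xi_{r'}(s)|^2 .$$
Summing over all pairs, and including the terms $r=r'$, we get
$$\bE\|x_2\|_4^4\le\sum_r\|\xi_r\|^4+\frac1L\|x_1\|_4^4+\sum_s\Big(\sum_r|\xi_r(s)|^2\Big)^2\le4n .$$
Fix an outcome with $\|x_2\|_4^4\le4n$, and put $e_i=\bigvee_{l=1}^Ld_lq_id_l$. Then $\tr e_i\le4L/\Lambda_i$, which is the required bound. Each row of $\cC x_2$ has the form $\xi d_l$, where $\xi$ is the corresponding row of $\cC x_1$, and
$$\|\xi d_le_1\|\ge\|\xi d_l\,(d_lq_1d_l)\|=\|\xi q_1\| .$$
The same reasoning applies to $\cA x_2$ and $e_2$. So \eqref{first} holds with $x_2,e_1,e_2$ in place of $x_1,q_1,q_2$.

Finally let $x_3=x_2\,\chi_{[0,50]}(|x_2|)$. Then $\|x_2-x_3\|_2\le\|x_2\|_4^2/50\le0.04\sqrt n$. As $\cC$ and $\cA$ are isometries for $\|\cdot\|_2$, both $\|(\cC x_3)e_1\|_2$ and $\|(\cA x_3)e_2\|_2$ are at least $0.05\sqrt n$. The contraction $x=x_3/50$ has the stated properties.
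\end{proof}

\section{Describing the spaces which satisfy the inequality}

Huang and Sukochev \cite{HS} have recently shown that the UMD property always passes from a symmetric function space to the associated spaces of operators. For $\LPR_q$ the situation is the opposite. In the next theorem the trace of a finite factor is normalised by $\tau(1)=1$.

\begin{theorem}\label{main}
Let $2\le q<\infty$.
\begin{enumerate}
\item For $1\le p\le\infty$, the Schatten class $\cS^p$ has $\LPR_q$ if and only if $p=2$. In particular, there are UMD spaces of type $2$ which fail $\LPR_q$ for every $q$.
\item Let $\M$ be a factor of type $\mathrm{II}_1$ or $\mathrm{II}_\infty$, and let $\rho$ be a rearrangement invariant Banach function norm on $(0,\tau(1))$ with the Fatou property. Then $L^\rho(\tM)$ has $\LPR_q$ if and only if $\rho$ is equivalent to the $L^2$ norm. In particular an Orlicz space $L^\varphi(\tM)$ has $\LPR_q$ only if it equals $L^2(\M,\tau)$ with an equivalent norm.
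\end{enumerate}
\end{theorem}

For the second part we record a standard consequence of type $2$. Write $\omega(t)=t^{-1/2}\rho(\chi_{(0,t)})$ for finite $t\in(0,\tau(1)]$.

\begin{lemma}\label{convex}
Suppose that $L^\rho(0,\tau(1))$ has type $2$. Then there is a constant $C_2$ such that
\begin{equation}\label{lower}
\omega(t)\|g\|_{L^2}\le C_2\,\rho(g)
\end{equation}
whenever $g\ge0$ is decreasing and vanishes outside $(0,t)$. Moreover $\omega(t)\le C_2\,\omega(t')$ for $t'\le t$. If $\omega$ is bounded above and bounded away from zero, then $\rho$ is equivalent to the $L^2$ norm.
\end{lemma}

\begin{proof}
A Banach lattice of type $2$ is $2$-convex \cite[Section 1.f]{LT}. That is,
$$\rho\Big(\big(\textstyle\sum_k|g_k|^2\big)^{1/2}\Big)\le C_2\big(\textstyle\sum_k\rho(g_k)^2\big)^{1/2}.$$
If $g$ is constant on each of $m$ equal subintervals of $(0,t)$, applying this to the $m$ cyclic rearrangements of $g$ gives \eqref{lower}. The general case follows by approximation from below. Taking $g=\chi_{(0,t')}$ gives the second claim.

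If $g\ge0$ is a decreasing step function, write $g^2=\sum_k\lambda_k\chi_{(0,t_k)}$ with $\lambda_k\ge0$. Then
$$\rho(g)^2\le C_2^2\sum_k\lambda_kt_k\,\omega(t_k)^2\le C_2^2(\sup\omega)^2\|g\|_{L^2}^2 .$$
Together with \eqref{lower} and the Fatou property, this proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Hilbert spaces have $\LPR_q$, so only necessity requires proof. For each $L$, take $n$, $x$, $e_1$ and the row partition from Theorem \ref{matrix}. By \eqref{signs},
\begin{equation}\label{mass}
\bE\|x_\varepsilon e_1\|_2^2\ge10^{-6}n .
\end{equation}

(1) If $p<2$, then $\cS^p$ does not have type $2$. Let $2<p\le\infty$. The matrix $x_\varepsilon e_1$ has rank at most $4n/L$, so H\"older's inequality gives
$$\|x_\varepsilon\|_p\ge\|x_\varepsilon e_1\|_p\ge(4n/L)^{1/p-1/2}\|x_\varepsilon e_1\|_2 .$$
Since $\|x\|_p\le n^{1/p}$, we obtain from \eqref{mass} that
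\begin{equation}\label{growth}
\big(\bE\|x_\varepsilon\|_p^2\big)^{1/2}\ge10^{-3}(L/4)^{1/2-1/p}\|x\|_p .
\end{equation}
As $L$ is arbitrary, Proposition \ref{fourier} shows that $\cS^p$ fails $\LPR_q$.

(2) Suppose that $L^\rho(\tM)$ has $\LPR_q$ with constant $C$. It then has type $2$. It also contains an isometric copy of $L^\rho(0,\tau(1))$, so Lemma \ref{convex} applies.

Let $0<t\le T\le\tau(1)$ with $T$ finite, and choose $L$ with $4T/L\le t$. Since $\M$ is a type II factor, there is a $*$-morphism $J_T:M_n\to\M$ with $\tau\circ J_T=T\tr$. The norm $\|y\|=\rho(\mu(J_Ty))$ on $M_n$ is unitarily invariant, and it inherits $\LPR_q$ with constant $C$. Because $x$ is a contraction, $\|x\|\le\omega(T)\sqrt T$. The function $\mu(J_T(x_\varepsilon e_1))$ vanishes outside $(0,t)$ and has $L^2$ norm $(T/n)^{1/2}\|x_\varepsilon e_1\|_2$. So \eqref{mass}, \eqref{lower} and Proposition \ref{fourier} give
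$$10^{-3}\omega(t)\sqrt T\le C_2\big(\bE\|x_\varepsilon\|^2\big)^{1/2}\le C_2C\,\omega(T)\sqrt T .$$
Thus $\omega(t)\le10^3C_2C\,\omega(T)$ for all $t\le T$. By Lemma \ref{convex} we also have $\omega(T)\le C_2\,\omega(t)$. Hence $\omega$ is bounded above and away from zero, and $\rho$ is equivalent to the $L^2$ norm.
\end{proof}

The one-sided square function inequality fails as well. For the function $F$ associated with $x$ in Proposition \ref{fourier}, we have $\sum_{r,j}|P_{I_{r,j}}F|^2=|\phi|^2\,V^*|\cC x|^2V$. The proof of \eqref{growth} gives the same lower bound for $\|\cC x\|_p$.

The classical application of Rubio de Francia's inequality is the multiplier theorem of \cite{CRS}. It concerns bounded functions $m$ whose $\beta$-variation
$$\sup_{\lambda_0<\dots<\lambda_l}\Big(\sum_k|m(\lambda_k)-m(\lambda_{k-1})|^\beta\Big)^{1/\beta}$$
on the dyadic intervals $\pm[2^d,2^{d+1})$ is bounded uniformly in $d$. Such a function is a multiplier of the scalar space $L^p(\bR)$ when $|\frac12-\frac1p|<\frac1\beta$, and hence for all $1<p<\infty$ when $\beta\le2$. The scalar range extends to suitable Banach function spaces \cite{ALV}. For $\cS^p$-valued functions, the theorem of Hyt\"onen and Potapov \cite{HP} gives only the range $|1-\frac2p|<\frac1\beta$. For Schur multipliers the case $\beta=1$ is treated in \cite{CLM}. We show that the loss is unavoidable.

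\begin{theorem}\label{mult}
Let $1<p<\infty$ and $1\le\beta<\infty$, with $|1-\frac2p|>\frac1\beta$. There is a function $m:\bR\to[-1,1]$, with $\beta$-variation at most $4$ on every dyadic interval, which is not a Fourier multiplier of $L^q(\bR;\cS^p)$ for any $1\le q\le\infty$. Moreover the Schur multiplier $[m(s-r)]_{r,s\in\bZ}$ is unbounded on $\cS^p$.
\end{theorem}

\begin{proof}
For each $L$ take the data of Theorem \ref{matrix}. If $p>2$, then
$$\|\cA x\|_p\ge(4n/L^2)^{1/p-1/2}\|(\cA x)e_2\|_2\ge\tfrac12\,10^{-3}L^{1-2/p}\|x\|_p .$$
The map $\cA$ is self-adjoint on $\cS^2$. By duality, for every $1<p<\infty$ its norm on $(M_n,\|\cdot\|_p)$ is at least $\frac12\,10^{-3}L^{|1-2/p|}$.

Choose the powers of two $\nu_r$ in Proposition \ref{fourier} so that no power is used for two values of $L$. Let $m=(-1)^jL^{-1/\beta}$ on the intervals $I_{r,j}$ belonging to $L$, and let $m=0$ off all these intervals. On a dyadic interval used for $L$, the function $m$ has at most $L+1$ jumps and is bounded by $L^{-1/\beta}$. Its $\beta$-variation there is therefore at most $2(1+1/L)^{1/\beta}\le4$.

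By Proposition \ref{fourier}, the multiplier norm of $m$ is at least the norm of $L^{-1/\beta}\cA$, for every $L$. This tends to infinity with $L$. Restricting the Schur multiplier to the rows $-\nu_1,\dots,-\nu_n$ and the columns $1,\dots,n$ gives exactly $L^{-1/\beta}\cA$, so it is unbounded too.
\end{proof}

We end with a comment on the exponents and on what remains open.

\begin{remark}
The powers of $L$ found above cannot be increased. For any row partition, $y\mapsto y^{(j)}$ is a difference of two maps, each of which becomes a block triangular truncation after a permutation of the rows. So its norm on $\cS^{p_0}$ is bounded by a constant $C_{p_0}$ for $2\le p_0<\infty$ \cite{GK}. Hence $\|\cC\|\le C_{p_0}L^{1/2}$ and $\|\cA\|\le C_{p_0}L$ on $\cS^{p_0}$. Interpolate with $\cS^2$ and take $p_0$ large. For $2<p<\infty$ and each $\eta>0$, the norms of $\cC$ and $\cA$ on $\cS^p$ are then $O(L^{1/2-1/p+\eta})$ and $O(L^{1-2/p+\eta})$ respectively.

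We have not decided the endpoint $|1-\frac2p|=\frac1\beta$ in Theorem \ref{mult}. Nor do we classify all symmetric ideals of $B(\ell^2)$ with $\LPR_q$. There the trace of a projection cannot be made small, while Ramsey's theorem makes $n$ very large compared with $L$. The argument therefore does not exclude ideals which differ from $\cS^2$ only by a slowly varying factor.
\end{remark}

\end{document}
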